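\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\bar{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title[Modular correspondences of composite level]{Unlikely intersections with modular correspondences of composite level}
\author{Claude}
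\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The open case of the Zilber--Pink conjecture for curves in $Y(1)^n$ concerns points at which two disjoint pairs of coordinates are isogenous. We consider an arbitrary curve over the algebraic numbers that lies in no proper special subvariety. We prove that, at all but finitely many such points, each of the two isogeny degrees is a product of a bounded number of primes and a small cofactor. In particular, the predicted finiteness holds for every curve when one of the degrees has only small prime factors. No asymmetry or degeneration hypothesis is imposed. The case of prime degrees remains open. For the proof, we show that the divisors of an isogeny degree force the conjugates of the point to approach the boundary at many different scales, whereas two isogeny relations allow only boundedly many scales.
\end{abstract}

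\maketitle

\tableofcontents

\section{Introduction}

Andr\'e showed in \cite{And98} that an irreducible plane curve with infinitely many points whose coordinates are both singular moduli is a horizontal line, a vertical line, or a modular curve. Pila extended this to subvarieties of $Y(1)^n$ in \cite{Pil11}. Here $Y(1)=\mathbb{A}^1$ is the coarse moduli space of elliptic curves. Both theorems are instances of a conjecture that goes back to Zilber \cite{Zil02} and Pink \cite{Pin05}.

Let $\Phi_M$ be the modular polynomial of level $M\in\N=\{1,2,\dots\}$. It vanishes at a pair of $j$-invariants exactly when the two elliptic curves are linked by a cyclic isogeny of degree $M$. A special subvariety of $Y(1)^n$ is an irreducible component of a locus defined by equations $\Phi_M(x_i,x_{i'})=0$ and equations $x_i=\xi$, where $\xi$ is a singular modulus. We call a closed irreducible curve in $Y(1)^n$ \emph{Hodge generic} if it lies in no proper special subvariety.

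\begin{conj}[Zilber--Pink for curves in $Y(1)^n$]\label{conj:zp}
A Hodge generic curve $\cC\subset Y(1)^n$ has only finitely many points that lie on special subvarieties of codimension at least $2$.
\end{conj}

Suppose that $\cC$ is defined over $\Qbar$. Habegger and Pila dealt with all special subvarieties that have a constant coordinate in Theorem 2 of \cite{HP12}. This leaves the points $x\in\cC$ that satisfy
\begin{equation}\label{eq:tworelations}
\Phi_M(x_{i_1},x_{i_2})=\Phi_N(x_{i_3},x_{i_4})=0
\end{equation}
for some $M,N\in\N$ and two distinct two-element sets $\{i_1,i_2\}$ and $\{i_3,i_4\}$. They also proved the conjecture for asymmetric curves, that is, curves on which the non-constant coordinates have distinct degrees, with at most one exceptional pair.

Further progress has come from the method of $G$-functions. Daw and Orr \cite{DO25} treated curves whose closure in $(\mathbb{P}^1)^n$ contains $(\infty,\dots,\infty)$. Other conditions at the boundary were handled by Papas \cite{Pap24} and by Daw, Orr, and Papas \cite{DOP25}. Recently, Papas \cite{Pap26} proved finiteness for every curve when the two pairs in \eqref{eq:tworelations} have an index in common, which settles the case $n=3$.

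What remains is the case of two disjoint pairs, which is a problem about curves in $Y(1)^4$. The results above do not apply to these points if, for instance, $\cC$ is a general complete intersection of three hypersurfaces of multidegree $(a,a,a,a)$. We obtain a finiteness theorem that holds for every curve and restricts one of the levels instead.

For $r\in\N$ and $\epsilon>0$, we call $M\in\N$ \emph{$(r,\epsilon)$-almost prime} if $M=km$ with $k,m\in\N$, where $k\leq M^{\epsilon}$ and $m$ has at most $r$ prime factors, counted with multiplicity.

\begin{thm}\label{thm:main}
Let $\cC\subset Y(1)^n$ be a Hodge generic curve, defined over $\Qbar$. There exists $r=r(\cC)\in\N$ with the following property. For every $\epsilon>0$, only finitely many points of $\cC$ satisfy a pair of equations \eqref{eq:tworelations} in which $M$ is not $(r,\epsilon)$-almost prime.
\end{thm}

There is no condition on $N$. In particular, the finiteness predicted by Conjecture \ref{conj:zp} holds for smooth levels:

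\begin{cor}\label{cor:smooth}
Let $\cC$ be as in Theorem \ref{thm:main}. There exists $\delta=\delta(\cC)>0$ such that only finitely many points of $\cC$ satisfy a pair of equations \eqref{eq:tworelations} in which every prime factor of $M$ is less than $M^{\delta}$.
\end{cor}

Thus, whatever the curve, we get finiteness if $M$ runs over a set of integers whose largest prime factor is $M^{o(1)}$. Examples are the factorials, the products of the first few primes, and the integers composed of primes from a fixed finite set. Theorem \ref{thm:main} falls short of Conjecture \ref{conj:zp}: it says nothing about points at which both levels are almost prime, for example both prime.

We deduce Theorem \ref{thm:main} in Section \ref{sec:finite} by the strategy of Pila and Zannier \cite{PZ08}, as adapted to this setting in \cite{HP12}. The new input is a lower bound for Galois orbits. We call $P\in Y(1)^4(\Qbar)$ \emph{doubly isogenous of levels $(M,N)$} if none of its coordinates $x_1,\dots,x_4$ is a singular modulus and $\Phi_M(x_1,x_2)=\Phi_N(x_3,x_4)=0$.

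\begin{thm}\label{thm:galois}
Let $\cC\subset Y(1)^4$ be a Hodge generic curve, defined over $\Qbar$. There exist $r\in\N$ and $c>0$, depending only on $\cC$, with the following property. If $P\in\cC(\Qbar)$ is doubly isogenous of levels $(M,N)$, then each of $M$ and $N$ can be written as $km$ with $k,m\in\N$, where
\[ k\leq c\,[\Q(P):\Q]^{c} \]
and $m$ has at most $r$ prime factors, counted with multiplicity.
\end{thm}

The proof does not use $G$-functions. It compares two descriptions of the numbers $\log^+|x_1|_w$, where $w$ runs over the places of a field of definition of $P$. Let $h$ be the height of $x_1$.

The first description uses only one of the isogenies. The Galois group acts on its cyclic kernel by scalars, so it preserves every subgroup of the kernel. Hence all intermediate quotients are defined over the same field, and they all have nearly the same height. We show in Section \ref{sec:heights} that each divisor $e$ of $M$ therefore singles out a set of places that contribute about $h/e$ to the height. If the degree of $P$ is small and $M$ has many divisors, then the numbers $\log^+|x_1|_w$ have many different orders of magnitude.

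The second description uses both isogenies. Near a pole of $x_1$, the two period relations can be combined into one that involves no logarithm. We deduce in Section \ref{sec:boundary} that, above any fixed place of the ground field, the numbers $\log^+|x_1|_w$ lie in a bounded number of short intervals. Section \ref{sec:levels} plays the two descriptions off against each other.

Several of these steps have precedents. The formula in Section \ref{sec:heights} is an instance of Weil's decomposition theorem (see \cite{Bom83}), here with an error term that is independent of the level. Bilu and Parent \cite{BP11} combined an analysis at the cusps with isogeny estimates in their work on rational points of modular curves. Daw and Orr \cite{DO25} use two isogenies to eliminate $2\pi\sqrt{-1}$ from period relations. At places of good reduction, we use the same $p$-adic periods as \cite{DOP25}.

\section{Preliminaries}\label{sec:prelim}

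We write $\log^+t=\log\max\{1,t\}$, and $\|a\|$ for the maximum norm of an integer vector $a$. Euler's function is denoted by $\phi$. Dedekind's function is
\[ \psi(e)=e\prod_{p\mid e}\left(1+p^{-1}\right). \]
It satisfies $e\leq\psi(e)\leq e^2$, and $\psi(e')/\psi(e)\geq e'/e$ whenever $e\mid e'$. The letter $j$ denotes both the $j$-invariant and the modular function on the upper half-plane $\HH$. We apply it to tuples coordinatewise.

For a place $w$ of a number field $L$, the absolute value $|\cdot|_w$ extends one of the standard absolute values on $\Q$. We set $n_w=[L_w:\Q_w]/[L:\Q]$. The absolute logarithmic height of $\alpha\in L$ is then
\[ h(\alpha)=\sum_w n_w\log^+|\alpha|_w. \]
Each $n_w$ is at least $1/[L:\Q]$, and the $n_w$ above a given place of a subfield add up to at most $1$. If $f$ and $g$ are rational functions on an irreducible curve over $\Qbar$ and $f$ is non-constant, then $h(g(s))\ll 1+h(f(s))$ for all algebraic points $s$ that are not poles. See \cite{BG06} for such facts.

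We need two results on isogenies.

\begin{thm}[Masser--W\"ustholz, Gaudron--R\'emond]\label{thm:isogeny}
Let $E$ and $E'$ be elliptic curves over a number field of degree $d$ that are isogenous over $\Qbar$. Then they are linked by an isogeny of degree at most $c\,d^4\max\{1,h(j(E))\}^2$, where $c$ is an absolute constant.
\end{thm}

This is a weakened form of Th\'eor\`eme 1.4 in \cite{GR14}, which refines \cite{MW90}. We have bounded the Faltings height in terms of $h(j(E))$ by Proposition 2.1 in \cite{Sil86}. If $E$ has no complex multiplication, then $\Hom(E,E')$ has rank one and its two generators are the only cyclic isogenies from $E$ to $E'$. The theorem therefore bounds the levels of a doubly isogenous point.

\begin{thm}[Pazuki, Theorem 1.1 in \cite{Paz19}]\label{thm:pazuki}
If two elliptic curves $E$ and $E'$ over $\Qbar$ are linked by an isogeny of degree $e$, then $|h(j(E))-h(j(E'))|\leq 10+12\log e$.
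\end{thm}

The following functional transcendence statement is well known and also underlies \cite{HP12}.

\begin{lem}\label{lem:independence}
Let $\cC\subset Y(1)^n$ be a Hodge generic curve over $\CC$, and let $I$ be the set of indices of its non-constant coordinates. Let $\omega=(\omega_1,\dots,\omega_n)$ be a non-constant holomorphic map from a disc to $\HH^n$ such that $j(\omega)$ takes values in $\cC$. Then the $\omega_i$ with $i\in I$ are algebraically independent over $\CC$.
\end{lem}

\begin{proof}
Over a finite cover of $\cC$, the coordinates in $I$ are the $j$-invariants of non-isotrivial, pairwise non-isogenous families of elliptic curves. The generic Mumford--Tate group of their product has derived group $\SL_2^I$. By Theorem 1 in \cite{And92}, the connected algebraic monodromy group is normal in $\SL_2^I$. It projects non-trivially to every factor, so it is all of $\SL_2^I$. By analytic continuation, a polynomial that vanishes at $(\omega_i)_{i\in I}$ vanishes on a monodromy orbit in $\HH^I$. Such an orbit is Zariski dense, so the polynomial is zero.
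\end{proof}

We now fix the notation for Sections \ref{sec:boundary} to \ref{sec:finite}. Let $\cC\subset Y(1)^4$ be a Hodge generic curve over $\Qbar\subset\CC$. Its Galois conjugates are Hodge generic as well. Choose a finite extension of its function field over which each coordinate is the $j$-invariant of an elliptic curve in Legendre form. Let $X$ be the corresponding smooth projective curve. We denote the coordinates, seen as functions on $X$, by $j_1,\dots,j_4$ and the Legendre curves by $\cE_1,\dots,\cE_4$. Then $\cE_i$ is an elliptic scheme over the complement of the poles of $j_i$. If $X^\circ$ is the complement of the poles of all the $j_i$, then $X^\circ\to\cC$ is finite and surjective.

Let $K$ be a number field over which all these data are defined, including the zeros and poles of the non-constant $j_i$. From Section \ref{sec:boundary} on, implied constants may depend on these data.

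\section{Heights along a cyclic isogeny}\label{sec:heights}

This section concerns a single elliptic curve with a cyclic subgroup. All implied constants in it are absolute.

\begin{prop}\label{prop:decomposition}
Let $E$ be an elliptic curve over a number field $L$, and let $G\subset E(\bar L)$ be a cyclic subgroup of order $M$ that is stable under $\Gal(\bar L/L)$. Set $\lambda_w=\log^+|j(E)|_w$ for each place $w$ of $L$. One can attach to each $w$ a divisor $\kappa_w$ of $M$ in such a way that:
\begin{enumerate}
\item if $w$ is finite, then $\log^+|j(E/G)|_w=\lambda_w\kappa_w^2/M$;
\item for every divisor $e$ of $M$,
\[ \sum_{w:\ e\mid\kappa_w}n_w\lambda_w=\frac{h(j(E))}{\psi(e)}+O(1). \]
\end{enumerate}
\end{prop}

We first record how the Tate parameter changes under a cyclic isogeny. Recall from Chapter V of \cite{Sil94} that an elliptic curve $E$ over $\bar\Q_p$ with $|j(E)|>1$ has a uniformization $E(\bar\Q_p)=\bar\Q_p^{\ast}/q^{\Z}$. Here $|q|=|j(E)|^{-1}$, and $q$ is the value at $1/j(E)$ of a fixed power series in $T+T^2\Z[[T]]$.

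\begin{lem}\label{lem:tate}
Let $E$ be such a curve and let $G$ be a cyclic subgroup of order $e$. Let $t$ be the number of elements of $G$ that are represented by roots of unity. Then $E/G$ is a Tate curve whose parameter $q'$ satisfies $(q')^{e/t}=q^t$.
\end{lem}

\begin{proof}
The elements in question form the group $\mu_t$ of $t$-th roots of unity. Raising to the $t$-th power identifies $E/\mu_t$ with the Tate curve of parameter $q^t$. The image of $G$ in that curve has order $e/t$ and contains no non-trivial class of a root of unity. Its pre-image in $\bar\Q_p^{\ast}$ is therefore torsion-free and contains $q^{t\Z}$ with index $e/t$. So it is generated by an element $q'$ with $(q')^{e/t}=q^t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decomposition}]
For $e\mid M$, let $G_e$ be the subgroup of $G$ of order $e$ and set $E_e=E/G_e$. The Galois group acts on $G$ by scalars, so $G_e$ and $E_e$ are defined over $L$. We will choose $\kappa_w$ such that, for all $e\mid M$,
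\begin{equation}\label{eq:local}
\log^+|j(E_e)|_w=\frac{\gcd(\kappa_w,e)^2}{e}\,\lambda_w+
\begin{cases}0&\text{if $w$ is finite,}\\ O(e)&\text{if $w$ is infinite.}\end{cases}
\end{equation}
Extend each $w$ to $\bar L$ in some way.

Let $w$ be finite. If $\lambda_w=0$, then all the $E_e$ have potentially good reduction and we take $\kappa_w=1$. If $\lambda_w>0$, let $\kappa_w$ be the number of elements of $G$ that are represented by roots of unity in the Tate uniformization. As $G$ is cyclic, exactly $\gcd(\kappa_w,e)$ of them lie in $G_e$. So \eqref{eq:local} follows from Lemma \ref{lem:tate}. Taking $e=M$ gives (1).

Let $w$ be infinite. For a lattice $\Lambda\subset\CC$ and $\omega\in\Lambda\setminus\{0\}$, set
\[ y(\Lambda,\omega)=\frac{\operatorname{area}(\CC/\Lambda)}{|\omega|^2},\qquad y(\Lambda)=\max_{\omega}y(\Lambda,\omega). \]
Then $y(\Lambda)$ is the imaginary part of the point of the standard fundamental domain that corresponds to $\Lambda$. Hence
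\[ y(\Lambda)\geq\sqrt3/2\qquad\text{and}\qquad\log^+|j(\CC/\Lambda)|=2\pi y(\Lambda)+O(1). \]
If $\omega,\omega'\in\Lambda$ are linearly independent over $\R$, then the area is at most $|\omega||\omega'|$, so $y(\Lambda,\omega)\,y(\Lambda,\omega')\leq1$.

Write $E(\CC)=\CC/\Lambda$ and $G_e=\Lambda_e/\Lambda$, and let $\omega$ be a shortest non-zero vector of $\Lambda$. Let $\kappa_w$ be the order of $G\cap(\R\omega/\Z\omega)$, and set $t=\gcd(\kappa_w,e)$. Then $\Lambda_e\cap\R\omega$ is generated by $\omega/t$, and
\[ y(\Lambda_e,\omega/t)=\frac{t^2}{e}\,y(\Lambda)\geq\frac{\sqrt3}{2e}. \]
So $y(\Lambda_e,\omega')\leq 2e/\sqrt3$ for every $\omega'\in\Lambda_e\setminus\R\omega$. It follows that $y(\Lambda_e)=(t^2/e)y(\Lambda)+O(e)$. Since $t^2/e\leq e$, this proves \eqref{eq:local}.

Set $h=h(j(E))$. We multiply \eqref{eq:local} by $en_w$, sum over $w$, and apply Theorem \ref{thm:pazuki}. The result is
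\[ \sum_w n_w\lambda_w\gcd(\kappa_w,e)^2=eh+O(e^2). \]
Let $A(e)$ denote the left-hand side in (2). Jordan's function
\[ J(t)=t^2\prod_{p\mid t}(1-p^{-2})=\phi(t)\psi(t) \]
satisfies $\sum_{t\mid u}J(t)=u^2$ for every $u\in\N$. Therefore
\[ \sum_{t\mid e}J(t)A(t)=eh+O(e^2)\qquad(e\mid M). \]
M\"obius inversion yields
\[ J(e)A(e)=\phi(e)h+O\Big(\sum_{t\mid e}t^2\Big)=\phi(e)h+O(e^2). \]
Dividing by $J(e)\geq 6e^2/\pi^2$, we obtain (2).
\end{proof}

\section{Distances to the boundary}\label{sec:boundary}

Throughout this section, we assume that none of $j_1,\dots,j_4$ is constant. We fix a place $v$ of $K$, on which constants may depend. We write $F$ for the completion of $\bar K_v$, so $F$ is $\CC$ or $\CC_p$.

\begin{prop}\label{prop:scales}
There exist $r_v\in\N$ and $c_v>0$ with the following property. Let $H\geq2$, and consider all $z\in X^\circ(\bar K_v)$ such that $\log^+|j_1(z)|_v\leq H$ and
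\[ \Phi_M(j_1(z),j_2(z))=\Phi_N(j_3(z),j_4(z))=0\quad\text{for some }M,N\leq H. \]
Then the numbers $\log^+|j_1(z)|_v$ lie in a union of $r_v$ intervals of length $c_v\log H$.
\end{prop}

The intervals depend on $H$, and we have no control over their position. The source of the proposition is the following variant of the familiar gap principle from Diophantine approximation.

\begin{lem}\label{lem:linear}
Let $\ell$ be a linear form in $m$ variables with coefficients in $F$. Let $H\geq2$ and $B=m\cdot m!\,H^m$. The numbers $\log|\ell(a)|$, where $a\in\Z^m$, $\|a\|\leq H$, and $\ell(a)\neq0$, lie in a union of $m$ intervals of length $\log B$.
\end{lem}

\begin{proof}
Cover this finite set greedily by closed intervals, starting at its largest element. If $m$ intervals do not suffice, we find vectors $a_0,\dots,a_m$ as in the lemma with
\[ |\ell(a_i)|>B\,|\ell(a_{i+1})|>0\qquad(0\leq i<m). \]
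By Cramer's rule, there is a non-trivial relation $\sum_i t_ia_i=0$ with integers $t_i$ of ordinary absolute value at most $m!\,H^m$. Let $i$ be minimal with $t_i\neq0$. Then $i<m$ and
\[ t_i\ell(a_i)=-\sum_{i'>i}t_{i'}\ell(a_{i'}). \]
If $F=\CC$, we have $|t_i|\geq1$. If $F=\CC_p$, we have $|t_i|\geq(m!\,H^m)^{-1}$ and $|t_{i'}|\leq1$. In either case $|\ell(a_i)|\leq B\,|\ell(a_{i+1})|$, which is a contradiction.
\end{proof}

\begin{lem}\label{lem:zeros}
Let $f_1,\dots,f_m\in F[[x]]$ have positive radius of convergence, and set $f_a=\sum_ia_if_i$ for $a\in\Z^m$. There exist $\rho>0$, $r\in\N$, and $c>0$ with the following property. Let $H\geq 2$, and consider all $\zeta\in F$ with $0<|\zeta|\leq\rho$ that are zeros of some $f_a\neq0$ with $\|a\|\leq H$. Then the numbers $\log|\zeta|$ lie in a union of $r$ intervals of length $c\log H$.
\end{lem}

\begin{proof}
Let $W$ be the $F$-span of the $f_i$. Choose $R\in\N$ such that no non-zero element of $W$ is divisible by $x^R$. Choose $\rho_0\in(0,1)$ below all the radii of convergence. The expressions $\max_{k<R}|b_k|$ and $\sum_k|b_k|\rho_0^k$ define two norms of an element $\sum_kb_kx^k$ of $W$. They are equivalent because $W$ has finite dimension and $F$ is complete.

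Write $f_a=\sum_k\ell_k(a)x^k$ with linear forms $\ell_k$. By the above, there is $c_0>0$ such that
\[ \Big|\sum_{k\geq R}\ell_k(a)\zeta^k\Big|\leq c_0|\zeta|^R\max_{k<R}|\ell_k(a)|\leq c_0|\zeta|\,T,\qquad T=\max_{k<R}|\ell_k(a)\zeta^k|, \]
whenever $|\zeta|\leq\rho_0$. Set $\rho=\min\{\rho_0,1/(2c_0)\}$.

Let $\zeta$ and $a$ be as in the lemma. Then $T>0$, and we pick $k<R$ at which this maximum is attained. The terms of index at least $R$ contribute at most $T/2$ to $f_a(\zeta)$. Since $f_a(\zeta)=0$, there must be $k'<R$ with $k'\neq k$ and
\[ \frac{T}{2R}\leq|\ell_{k'}(a)\zeta^{k'}|\leq T. \]
Hence
\[ (k'-k)\log|\zeta|=\log|\ell_k(a)|-\log|\ell_{k'}(a)|+O(1). \]
Lemma \ref{lem:linear}, applied to $\ell_0,\dots,\ell_{R-1}$, gives the claim with $r=R^2m^2$.
\end{proof}

To bring the isogeny relations into this form, we work near a pole $b\in X(K)$ of $j_1$. Let $x\in K(X)$ be a local parameter at $b$. It identifies a neighbourhood $\Delta$ of $b$ in $X(F)$ with a small disc around $0$. We shrink $\Delta$ whenever necessary and set $\Delta^\ast=\Delta\setminus\{b\}$. Let $\nu_i$ be the order of the pole of $j_i$ at $b$, with $\nu_i=0$ if there is no pole.

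On $F^\ast$, we use the principal value of the logarithm if $F=\CC$. If $F=\CC_p$, we use Iwasawa's logarithm, which is a homomorphism. In the ring $F[[x]][\log x]$, the symbol $\log x$ is an indeterminate with derivative $1/x$.

\begin{lem}\label{lem:periods}
For $\Delta$ small enough, there are $g_1,\dots,g_4\in F[[x]]$, convergent on $\Delta$, such that the functions $\tau_i=\nu_i\log x+g_i$ have the following properties.
\begin{enumerate}
\item For each $(i,i')\in\{(1,2),(3,4)\}$, there are $P_1,\dots,P_4\in F[U,V]$, of degree at most $1$ in each variable, such that the following holds. If $z\in\Delta^\ast\cap X(\bar K_v)$ and $\Phi_M(j_i(z),j_{i'}(z))=0$, then there is $a\in\Z^4$ with
\[ \|a\|\ll M\big(1+\big|\log|x(z)|\big|\big) \]
such that the polynomial $\sum_ka_kP_k$ is non-zero and vanishes at $(\tau_i(z),\tau_{i'}(z))$.
\item The elements $\tau_1,\dots,\tau_4$ of $F[[x]][\log x]$ are algebraically independent over $F$.
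\end{enumerate}
\end{lem}

\begin{proof}
We construct the $\tau_i$ and prove (1) case by case.

\emph{Case 1: $v$ is infinite.}

If $\nu_i=0$, let $\omega_i:\Delta\to\HH$ be a holomorphic period ratio of $\cE_i$, and set $\tau_i=2\pi\sqrt{-1}\,\omega_i$. If $\nu_i>0$, inverting the $q$-expansion of $j$ gives a function $q_i=x^{\nu_i}u_i$, where $u_i$ is holomorphic and nowhere zero on $\Delta$. We let $g_i$ be a holomorphic logarithm of $u_i$.

In both cases, $\omega_i=\tau_i/(2\pi\sqrt{-1})$ satisfies $j(\omega_i)=j_i$ on $\Delta^\ast$. Its real part is bounded. Its imaginary part is bounded away from zero and is $O(1+|\log|x||)$. So $\omega_i(z)$ is the image of $\sqrt{-1}$ under some $\sigma_i\in\SL_2(\R)$ with entries $O((1+|\log|x(z)||)^{1/2})$.

The modular relation gives $\omega_{i'}(z)=\gamma\,\omega_i(z)$ for an integer matrix $\gamma$ of determinant $M$. Then $\sigma_{i'}^{-1}\gamma\sigma_i\in\sqrt M\,\mathrm{SO}_2(\R)$, so the entries of $\gamma$ satisfy the required bound. Clearing the denominator in $\omega_{i'}=\gamma\,\omega_i$, we obtain (1). The $P_k$ are fixed multiples of $1$, $U$, $V$, and $UV$.

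\emph{Case 2: $v$ is finite.}

Say that $i$ is \emph{multiplicative} if $\nu_i>0$ or $|j_i(b)|>1$, and \emph{good} otherwise. For small $\Delta$, we have $|j_i|>1$ on all of $\Delta^\ast$ in the first case and $|j_i|\leq1$ on all of $\Delta$ in the second. Potentially good reduction is preserved by isogenies. So (1) is vacuous unless $i$ and $i'$ are of the same kind.

\emph{Case 2.1: Multiplicative indices.}

The Tate parameter of $\cE_i$ has the form $q_i=x^{\nu_i}u_i$, where $u_i$ is a convergent power series with $u_i(0)\neq0$. Set $g_i=\log u_i$, so that $\tau_i=\log q_i$. If $i$ and $i'$ are multiplicative, then Lemma \ref{lem:tate} gives $(M/t)\tau_{i'}(z)=t\,\tau_i(z)$ for some $t\mid M$. This proves (1).

\emph{Case 2.2: Good indices.}

Over a finite extension of $K_v$, the fibre of $\cE_i$ at $b$ has a Weierstrass equation with good reduction. The same change of variables gives an equation for $\cE_i$ whose coefficients are constant modulo $p$ on $\Delta$, once $\Delta$ is small. So all fibres over $\Delta$ have the same reduction $\bar E_i$ over $\bar{\mathbb{F}}_p$. Let $H_i$ be the first crystalline cohomology of $\bar E_i$, with scalars extended to $F$.

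Berthelot and Ogus \cite{BO83} construct isomorphisms
\[ H^1_{\mathrm{dR}}(\cE_{i,z})\otimes F\simeq H_i\qquad(z\in\Delta\cap X(\bar K_v)). \]
These are functorial for homomorphisms of elliptic curves. As $z$ varies, they identify $H_i$ with the horizontal sections of the Gauss--Manin connection over $\Delta$; see Lemmas 3.1 and 3.3 in \cite{DOP25} and Section 2.3 in \cite{Pap26}. The coordinates of an invariant differential of $\cE_i$ in a basis of $H_i$ are therefore convergent power series that solve its Picard--Fuchs equation. They are linearly independent because $j_i$ is not constant. We choose the basis such that the second coordinate has no zero on $\Delta$, and we let $\tau_i=g_i$ be the ratio of the two coordinates. Then the Hodge line of $\cE_{i,z}$ is spanned by $(\tau_i(z),1)$.

Let $i$ and $i'$ be good. For $\theta\in\Hom(\bar E_i,\bar E_{i'})$, set
\[ P_\theta(U,V)=\det\big(\theta^\ast(V,1),\,(U,1)\big). \]
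This polynomial is additive in $\theta$, and it is non-zero if $\theta$ is an isogeny. An isogeny $\cE_{i,z}\to\cE_{i',z}$ of degree $M$ respects the Hodge lines. Its reduction $\theta$ has degree $M$ and thus satisfies $P_\theta(\tau_i(z),\tau_{i'}(z))=0$.

The group $\Hom(\bar E_i,\bar E_{i'})$ is free of rank at most $4$, and the degree is a positive definite quadratic form on it. So $\theta$ has coordinates $O(\sqrt M)$ in a fixed basis. This proves (1), with the $P_k$ attached to the basis elements and padded with zeros if necessary.

\smallskip
We turn to (2). For infinite $v$, it follows from Lemma \ref{lem:independence}. For finite $v$, we compare with the complex case by means of the Schwarzian derivative $\{\cdot,\cdot\}$.

There is $\mathcal{R}\in\Q(T)$ such that $\{\omega,j\}=\mathcal{R}(j)$ for every local inverse $\omega$ of the modular function. By the chain rule, the functions from Case 1 satisfy
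\begin{equation}\label{eq:schwarz}
\{\tau_i,x\}=\{j_i,x\}+\mathcal{R}(j_i)\Big(\frac{dj_i}{dx}\Big)^2.
\end{equation}
The same equation holds in Case 2.1, because $\{\log q,j\}=\mathcal{R}(j)$ is an identity of Laurent series in $q$ over $\Q$. It also holds in Case 2.2. Indeed, the Schwarzian derivative of a ratio of independent solutions of the Picard--Fuchs equation is an element of $K(X)$ that is determined by the equation, so it can be computed over $\CC$.

Choose a field isomorphism $\iota:\CC_p\to\CC$ and apply it to the coefficients of the $\tau_i$. Let $\tilde\tau_1,\dots,\tilde\tau_4$ be the functions given by Case 1 for the embedding $\iota|_K$. Then $\iota(\tau_i)$ and $\tilde\tau_i$ are non-constant elements of the differential field $\CC((x))(\log x)$, whose field of constants is $\CC$. They have the same Schwarzian derivative by \eqref{eq:schwarz}. So they differ by a M\"obius transformation with complex coefficients. The $\tilde\tau_i$ are algebraically independent, and hence so are the $\tau_i$.
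\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scales}]
Take disjoint discs $\Delta$ as in Lemma \ref{lem:periods} around the poles of $j_1$. If $|y|$ is large, then $j_1-y$ has as many zeros in each disc as the order of the pole. These account for all its zeros, so $|j_1|$ is bounded outside the discs. It therefore suffices to treat the points $z$ in a single $\Delta^\ast$, which we may shrink independently of $H$. On it we have
\begin{equation}\label{eq:depth}
\log^+|j_1(z)|=-\nu_1\log|x(z)|+O(1).
\end{equation}

Let $z\in\Delta^\ast$ be as in the proposition. Lemma \ref{lem:periods}(1) provides non-zero polynomials $P$ and $P'$ with
\[ P(\tau_1(z),\tau_2(z))=P'(\tau_3(z),\tau_4(z))=0. \]
They are combinations of fixed polynomials with coefficient vectors $a,a'\in\Z^4$ of norm $O(H^2)$. In $F[U_1,\dots,U_4,T]$, set
\[ A=P(U_1+\nu_1T,\,U_2+\nu_2T),\qquad A'=P'(U_3+\nu_3T,\,U_4+\nu_4T). \]
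The polynomials $P(U_1,U_2)$ and $P'(U_3,U_4)$ are coprime because they involve different variables. The substitution $U_i\mapsto U_i+\nu_iT$ is an automorphism of the polynomial ring. So $A$ and $A'$ are coprime too.

We define $Q\in F[U_1,\dots,U_4]$ as follows. If one of $A$ and $A'$ does not involve $T$, let $Q$ be that polynomial. Otherwise, let $Q$ be their resultant with respect to $T$. In either case $Q$ is non-zero and lies in the ideal generated by $A$ and $A'$. A resultant is unchanged by a translation of the variable, so we also have
\[ Q(U_1+\nu_1T,\dots,U_4+\nu_4T)=Q(U_1,\dots,U_4). \]

Consider the convergent power series $f=Q(g_1,\dots,g_4)$. By the last identity, it is equal to $Q(\tau_1,\dots,\tau_4)$. So $f\neq0$ by Lemma \ref{lem:periods}(2). On the other hand, $A$ and $A'$ both vanish when $U_i=g_i(x(z))$ and $T=\log x(z)$. So $f(x(z))=0$.

The degrees of $A$ and $A'$ in $T$ are at most $2$. For each possible pair of degrees, $Q$ is given by a fixed polynomial expression of degree at most $4$ in $(a,a')$. Hence $f$ is a linear combination of finitely many fixed convergent power series, with integer coefficients of size $O(H^8)$. We shrink $\Delta$ so that Lemma \ref{lem:zeros} applies to these series. Together with \eqref{eq:depth}, that lemma proves the proposition.
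\end{proof}

\section{Factorization of the levels}\label{sec:levels}

We come to the proof of Theorem \ref{thm:galois}. Let $P\in\cC(\Qbar)$ be doubly isogenous of levels $(M,N)$, and choose $s\in X^\circ(\Qbar)$ above it. Set
\[ L=K(s),\qquad d=[L:\Q],\qquad h=h(j_1(s)). \]
Then $d\ll[\Q(P):\Q]$. The constants $c_1,c_2,\dots$ below are at least $1$ and do not depend on $P$. Constant coordinates are easily disposed of.

\begin{lem}\label{lem:constant}
If one of $j_1,\dots,j_4$ is constant, then $\max\{M,N\}\ll d^6$.
\end{lem}

\begin{proof}
By symmetry, we may assume that $j_1$ is constant. Then $j_2$ is not, since otherwise $\Phi_M(j_1,j_2)$ would vanish on all of $\cC$. Theorem \ref{thm:isogeny} gives $M\ll d^4$, and Theorem \ref{thm:pazuki} then gives $h(j_2(s))\ll d$. So $h(j_3(s))\ll d$, and $N\ll d^6$ by Theorem \ref{thm:isogeny}.
\end{proof}

The main step is the next proposition. It says that $M$ has no long chain of small, widely spaced divisors.

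\begin{prop}\label{prop:chain}
Suppose that none of $j_1,\dots,j_4$ is constant. There exist $r_0\in\N$, $c_1$, and $c_2$, independent of $P$, with the following property. If
\[ e_0\mid e_1\mid\dots\mid e_{r_0}\mid M\qquad\text{and}\qquad e_{i+1}\geq c_1d\,e_i\quad(0\leq i<r_0), \]
then $M\leq c_2e_{r_0}^{12}$.
\end{prop}

\begin{proof}
Choose a finite set $S$ of places of $K$ that contains the infinite places and is so large that the following hold:
\begin{enumerate}
\item $X$ has a smooth projective model over the ring of $S$-integers;
\item the divisors of $j_1$ and $j_2$ on this model have no vertical components;
\item distinct points among the zeros and poles of $j_1$ and $j_2$ extend to disjoint sections.
\end{enumerate}
Set $c_1=8|S|$ and $r_0=\sum_{v\in S}r_v$, with $r_v$ as in Proposition \ref{prop:scales}.

Since $h(j_3(s))\ll1+h$, Theorem \ref{thm:isogeny} gives $M,N\ll d^4\max\{1,h\}^2$. If $h\leq d^4$, then $M\ll d^{12}\leq e_{r_0}^{12}$ and we are done. So we assume that $h>d^4$. With $H=c_3h^3$ for a suitable $c_3\geq2$, we then have
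\begin{equation}\label{eq:H}
\max\{M,N,dh\}\leq H.
\end{equation}

Let $E=\cE_{1,s}$, and let $G$ be the kernel of a cyclic isogeny $\cE_{1,s}\to\cE_{2,s}$ of degree $M$. Both curves are defined over $L$ and the isogeny is unique up to sign, so $G$ is stable under $\Gal(\bar L/L)$. Let $\lambda_w$ and $\kappa_w$ be as in Proposition \ref{prop:decomposition}. We write $S_L$ for the set of places of $L$ above $S$.

We first bound the contribution of the other places. Let $w\notin S_L$ and $\lambda_w>0$. Then $s$ has the same reduction at $w$ as some pole $b$ of $j_1$, and as no other zero or pole of $j_1$ or $j_2$. By the choice of $S$ and Proposition \ref{prop:decomposition}(1),
\[ \frac{\kappa_w^2}{M}=\frac{\log|j_2(s)|_w}{\log|j_1(s)|_w}=\frac{\ord_b j_2}{\ord_b j_1}. \]
So $\kappa_w$ takes at most $\deg j_1$ different values at such places, and each of them is $\gg\sqrt M$. We apply Proposition \ref{prop:decomposition}(2) with $e$ equal to each of these values and find that
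\[ \sum_{w\notin S_L}n_w\lambda_w\ll\frac{h}{\sqrt M}+1. \]

A second application of Proposition \ref{prop:decomposition}(2) now gives
\[ \sum_{w\in S_L,\ e\mid\kappa_w}n_w\lambda_w=\frac{h}{\psi(e)}+O\Big(\frac{h}{\sqrt M}+1\Big)\qquad(e\mid M). \]
There is $c_4$ such that the error term is at most $h/(2\psi(e))$ in absolute value whenever
\begin{equation}\label{eq:small}
c_4\psi(e)\leq\min\{h,\sqrt M\}.
\end{equation}
For such an $e$, pick a place $w$ in the sum at which $\lambda_w$ is largest. The weights in the sum add up to at most $|S|$, and each of them is at least $1/d$. Hence
\begin{equation}\label{eq:scale}
\frac{h}{2|S|\psi(e)}\leq\lambda_w\leq\frac{2dh}{\psi(e)}.
\end{equation}

Suppose that $e_{r_0}$ satisfies \eqref{eq:small}. Then so does every $e_i$. Let $\mu_i$ be the number $\lambda_w$ that \eqref{eq:scale} provides for $e=e_i$. Since $\psi(e_{i+1})\geq8|S|d\,\psi(e_i)$, we have
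\[ \mu_{i+1}\leq\frac{h}{4|S|\psi(e_i)}\leq\frac{\mu_i}{2}. \]
So any two of $\mu_0,\dots,\mu_{r_0}$ differ by at least $\mu_{r_0}$, which is at least $h/(2|S|\psi(e_{r_0}))$.

On the other hand, a place $w\in S_L$ above $v\in S$ comes from a $K$-embedding $L\to\bar K_v$. This embedding takes $s$ to a point $z$ that satisfies the same two modular relations and has $\log^+|j_1(z)|_v=\lambda_w\leq dh$. By \eqref{eq:H} and Proposition \ref{prop:scales}, all the $\mu_i$ lie in a union of $r_0$ intervals of length $O(\log H)$. Two of them lie in the same interval, and so $h/\psi(e_{r_0})\ll\log H$.

Whether or not $e_{r_0}$ satisfies \eqref{eq:small}, we have shown that
\[ e_{r_0}^2\geq\psi(e_{r_0})\gg\min\Big\{\frac{h}{\log H},\,\sqrt M\Big\}. \]
Finally, $h/\log H\gg h^{1/2}\gg M^{1/6}$ by \eqref{eq:H}. So $e_{r_0}^2\gg M^{1/6}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
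If a coordinate is constant, then Lemma \ref{lem:constant} allows us to take $m=1$. Suppose that no coordinate is constant. By symmetry, it suffices to treat $M$.

Set $D=c_1d$. Write $M=km$, where all prime factors of $k$ are at most $D$ and all prime factors of $m$ exceed $D$. We claim that
\begin{equation}\label{eq:k}
k\leq c_2D^{24r_0}.
\end{equation}
This is clear if $k<D^{2r_0}$. Otherwise, we multiply the prime factors of $k$ together one at a time. This produces divisors $1=e_0\mid e_1\mid\dots\mid e_{r_0}$ of $k$ with $D\leq e_{i+1}/e_i<D^2$. Proposition \ref{prop:chain} gives $M\leq c_2D^{24r_0}$, and \eqref{eq:k} follows.

If $m$ has fewer than $13r_0$ prime factors, we have found the required factorization. Otherwise, list its prime factors with multiplicity as $p_1\leq p_2\leq\cdots$, and set $e_i=p_1\cdots p_i$ for $0\leq i\leq r_0$. Proposition \ref{prop:chain} applies again and gives
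\[ e_{r_0}^{13}\leq m\leq M\leq c_2e_{r_0}^{12}. \]
So $e_{r_0}\leq c_2$ and $M\leq c_2^{13}$. In this case, we use the factorization $M=M\cdot1$ instead. The theorem thus holds with $r=13r_0$.
\end{proof}

\section{Finiteness}\label{sec:finite}

To pass from Theorem \ref{thm:galois} to Theorem \ref{thm:main}, we need an upper bound for the degree of a doubly isogenous point. The counting argument is due to Habegger and Pila \cite{HP12}. We include it because we need the bound itself and not only the finiteness statement that they draw from it.

\begin{lem}\label{lem:counting}
Let $\epsilon>0$. If $P\in\cC(\Qbar)$ is doubly isogenous of levels $(M,N)$, then
\[ [\Q(P):\Q]\ll_\epsilon\max\{M,N\}^{\epsilon}. \]
\end{lem}

\begin{proof}
We use the following form of the Pila--Wilkie theorem \cite{PW06}, which is contained in Corollary 7.2 of \cite{HP16}. Let $Z\subset\R^{m_1}\times\R^{m_2}$ be definable in an o-minimal structure, and let $\eta>0$. Then there is $c>0$ with the following property. Suppose that, for some $T\geq1$, the points of $Z$ whose first component is an integer vector of norm at most $T$ have more than $cT^\eta$ distinct second components. Then there is a continuous path $[0,1]\to Z$ whose first component is semialgebraic and whose second component is non-constant.

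Let $\mathcal{F}\subset\HH$ be the closure of the standard fundamental domain, and set
\[ Z=\big\{(\gamma,\gamma',\omega)\in\GL_2^+(\R)^2\times\mathcal{F}^4:\ j(\omega)\in\cC(\CC),\ \omega_2=\gamma\omega_1,\ \omega_4=\gamma'\omega_3\big\}. \]
This set is definable in $\R_{\mathrm{an},\exp}$ by \cite{PS04}. Each conjugate of $P$ over $K$ gives a point of $Z$ at which $\gamma$ and $\gamma'$ are integer matrices of determinants $M$ and $N$. Their entries are bounded by a fixed polynomial in $\max\{M,N\}$ (Lemma 5.2 in \cite{HP12}). Distinct conjugates give distinct $\omega$.

If the lemma fails, we therefore obtain a path $(\gamma(t),\gamma'(t),\omega(t))$ in $Z$ such that $(\gamma,\gamma')$ is semialgebraic and $\omega$ is non-constant. The Zariski closure $Y\subset\GL_2(\CC)^2$ of the image of $(\gamma,\gamma')$ has dimension at most $1$.

Let $u$ be the number of constant coordinates of $\cC$. Since $\cC$ is Hodge generic and has a doubly isogenous point, each of the two pairs contains at most one of them. The corresponding $\omega_i$ are constant along the path. So $\omega(t)$ lies in the image of $Y\times(\mathbb{P}^1)^{2-u}$ under a morphism to $(\mathbb{P}^1)^4$, and this image has dimension at most $3-u$. Hence a non-zero polynomial in the other $4-u$ coordinates vanishes on the uncountable set $\omega([0,1])$.

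The analytic curve $j^{-1}(\cC(\CC))\subset\HH^4$ is covered by the images of countably many non-constant holomorphic maps from a disc. Our polynomial has uncountably many zeros on one of these discs, so it vanishes identically there. This contradicts Lemma \ref{lem:independence}.
\end{proof}

\begin{lem}\label{lem:compare}
Suppose that no coordinate of $\cC$ is constant. If $P\in\cC(\Qbar)$ is doubly isogenous of levels $(M,N)$, then $N\ll M^{14}$.
\end{lem}

\begin{proof}
We keep the notation of Section \ref{sec:levels}. Let $f\in K[U,V]$ be an irreducible polynomial with $f(j_1,j_2)=0$. It involves $V$ and does not divide $\Phi_M$. So the resultant of $f$ and $\Phi_M$ with respect to $V$ is a non-zero polynomial over $K$ that vanishes at $j_1(s)$.

The polynomial $\Phi_M$ has degree $\psi(M)$ in each variable. By \cite{Coh84}, its logarithmic height is $O(\psi(M)\log(2M))$. The resultant therefore has degree $O(M^2)$ and logarithmic height $O(M^3)$. As $j_1$ is non-constant, we get $d\ll M^2$ and $h\ll M^3$. Theorem \ref{thm:isogeny} now gives $N\ll d^4\max\{1,h\}^2\ll M^{14}$.
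\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $\cC$ denotes a Hodge generic curve in $Y(1)^n$. Only finitely many of its points satisfy \eqref{eq:tworelations} with two pairs that have an index in common, by Theorem 1.3 and Remark 8.4 in \cite{Pap26}. If one of the coordinates in \eqref{eq:tworelations} is a singular modulus, then so is the other coordinate of its pair. There are only finitely many such points by Theorem 2 in \cite{HP12}.

For the remaining points, we may fix the four distinct indices and assume that at least one such point exists. The projection of $\cC$ to these four coordinates is non-constant, because $\cC$ is Hodge generic. So it has finite fibres, and the closure of its image is a Hodge generic curve. We may therefore assume that $n=4$ and consider only doubly isogenous points $P$. For each $M$, the polynomial $\Phi_M(x_1,x_2)$ has finitely many zeros on $\cC$. It is thus enough to show that $M$ is $(r,\epsilon)$-almost prime once it is large.

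If a coordinate is constant, then Lemmas \ref{lem:constant} and \ref{lem:counting} give $\max\{M,N\}\ll\max\{M,N\}^{1/2}$. So $M$ is bounded.

Otherwise, let $r$ and $c$ be as in Theorem \ref{thm:galois}, and write $M=km$ accordingly. We apply Lemma \ref{lem:counting} with $\epsilon/(28c)$ in place of $\epsilon$, and then Lemma \ref{lem:compare}. This gives
\[ k\leq c\,[\Q(P):\Q]^c\ll_\epsilon\max\{M,N\}^{\epsilon/28}\ll_\epsilon M^{\epsilon/2}. \]
Hence $k\leq M^{\epsilon}$ for large $M$. The number $r$ does not depend on $\epsilon$, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
If $M>1$ is $(r,1/2)$-almost prime, then it has a divisor $m\geq M^{1/2}$ with at most $r$ prime factors. One of these is at least $M^{1/(2r)}$. The level $M=1$ contributes only finitely many points. So the corollary follows from Theorem \ref{thm:main} with $\epsilon=1/2$ and $\delta=1/(2r)$.
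\end{proof}

\end{document}
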